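\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{theo}[subsection]{Theorem}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\Af{\mathbf{A}_f}
\def\Zh{\widehat{\Z}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Hom{\mathrm{Hom}}
\def\Aut{\mathrm{Aut}}
\def\vol{\mathrm{vol}}
\def\eps{\varepsilon}
\def\ee{\mathfrak{e}}
\def\cc{\mathfrak{c}}
\def\uu{\mathfrak{u}}
\def\PP{\mathcal{P}}
\def\OO{\mathcal{O}}
\def\one{\mathbf{1}}
\def\pf{\noindent{\bf Proof.}\ }

\title{\bf A polynomial bound for the torsion subgroup of elliptic curves
over number fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the torsion subgroup of an elliptic curve over a number field
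of degree $d$ has order $O_\eps(d^{5/4+\eps})$.
\end{abstract}
\tableofcontents

\section{Presentation of the results.}

\subsection{Introduction.}
{\it Let $B(d)$ be the largest order of $E(K)_{\rm tors}$, for $E$ an
elliptic curve over a number field $K$ of degree $d$. After work of Mazur and
Kamienny, Merel \cite{Me} proved that $B(d)$ is finite. Oesterl\'e bounded the
primes that occur by $(1+3^{d/2})^2$, and Parent \cite{Pa} bounded the prime
powers, by $65(3^d-1)(2d)^6$ for powers of a prime $p\ge5$. As far as we know,
the published general bounds are still exponential. A polynomial bound is
conjectured \cite{CCS}, and Hindry and Silverman \cite{HS} ask whether
$B(d)\ll d\log\log d$, which is the true order for CM curves \cite{CP1}.
Polynomial bounds have been proved when $j(E)$ is integral \cite{HS} or
rational \cite{CP2,Bo} and, for points of prime order, under conjectures on
analytic ranks \cite{DS}.

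We prove that $B(d)\ll_\eps d^{5/4+\eps}$ (Corollary \ref{main} below). The
bound is unconditional and concerns the whole group. Its proof uses heights in
place of formal immersions.}

\subsection{Outline of the proof.}
Let $G=\Z/M\times\Z/N$ with $M\mid N$, and let $T=MN$. Let $X_G$ be the
projective modular curve over $\Q$ that classifies the pairs
$x=(E,\ G\hookrightarrow E)$; we call such a pair a {\em datum}. The curve has
$\varphi(M)$ geometric components, and $j$ has total degree $I_G=T^{2-o(1)}$ on
it. Write $d(x)=[\Q(x):\Q]$ and $T(x)=T$. Let $H(x)$ be the group of
$a\in\Zh^\times$ such that the diamond translate $\langle a\rangle x$ is Galois
conjugate to $x$.

Fix $0<\eps<1/100$, and suppose that there is a sequence of data $x_0$ with
$T_0=T(x_0)\to\infty$ and $d(x_0)\le T_0^{4/5-2\eps}$. We shall reach a
contradiction.

We first make the data extremal. Put $A=10^5/\eps$, fix $\eta>0$ very small in
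terms of $\eps$, and put $R=T_0^\eta$. Let $\PP$ be the set of primes in
$[R,2R]$ that do not divide $T_0$. If $T(x)\mid T_0$ and $r\in\PP$, let $p_x(r)$
be the proportion of $\PP$ that is congruent to $r$ modulo $H(x)$, and put
$$\kappa(x)=\max_{\emptyset\ne\PP'\subset\PP}\
(|\PP'|/|\PP|)^A\,\min_{r\in\PP'}p_x(r)\ \in[1/R,1].$$
Choose $x$, with $T(x)\mid T_0$, so as to minimize
$d(x)T(x)^{-4/5}\kappa(x)^{-A}$. From now on $G,M,N,T,d,H$ refer to this $x$.
Comparing $x$ with $x_0$ and with other data gives:

\begin{lemm}\label{min}
We have $d\le T^{4/5-\eps}$ and $T^\eta\le R\le T^{\eta/\eps}$. If
$T(x')\mid T$, $d(x')\le d$ and $H(x')\supset H$, then
$$d/d(x')\le (T/T(x'))^{4/5},\qquad \kappa(x')/\kappa(x)\le (T/T(x'))^{1/A}.$$
\end{lemm}

So $T\to\infty$. We write $a\lesssim b$ for $a\le T^{o(1)}b$. The curve $E$ and
the points of $G$ are defined over $K=\Q(x)$. A curve with integral
$j$-invariant has $O(d\log 2d)$ torsion points \cite{HS}, so $j(E)$ is not
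integral, and $E$ has no complex multiplication.

Let $D$ be the sum of the conjugates of $x$, and let $h$ be the absolute
logarithmic height of $j(E)$. Let $\hat h(D)$ be the N\'eron--Tate height of $D$
modulo the cusps. Put
$$Q=T/d\ \ge T^{1/5+\eps},\qquad \ee=\varphi(M)\,d\,h/I_G .$$
We shall see in Section 2 that $\ee$ is the intersection number of $D$ with a
typical orbit of cusps.

If the conjugates of $x$ were orthogonal, $\hat h(D)$ would have the size of
$dh$. But $D$ is torsion in the winding quotient, and in Section 3 we deduce:

\begin{theo}\label{height}
$\hat h(D)\le T^{\eps}\,dh/Q$.
\end{theo}

Thus the conjugates of $x$ meet one another very often. In Section 4 we use
functions of two variables that vanish along the diagonal to turn this into an
upper bound.

\begin{theo}\label{upper}
$\ee\lesssim T^{-\eps}\max(1,Q/M)$.
\end{theo}

Finally, the intersections of $D$ with the cusps give integers of size about
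$\exp\ee$. Section 5 uses the winding quotient again to show that they satisfy
deep congruences, and hence are large.

\begin{prop}\label{lower}
$\ee\gg R^{-5}\max(1,Q/M)$.
\end{prop}

For small $\eta$ the last two statements are incompatible. Since $\eps$ was
arbitrary, we obtain:

\begin{cor}\label{main}
For every $\eps>0$ there is a constant $C(\eps)$ such that, for every number
field $K$ of degree $d$ and every elliptic curve $E$ over $K$,
$$|E(K)_{\rm tors}|\le C(\eps)\,d^{5/4+\eps}.$$
\end{cor}

\noindent{\bf Remarks.} {\it We have not computed $C(\eps)$. We do not reach the
expected exponent $1$. For cyclic $G$ our two estimates read roughly
$Q\le\ee\le T/Q^4$, and this is the source of the exponent $5/4$.}

\section{Green functions on modular curves.}

\subsection{Notation and reminders.}
Let $X$ be a connected modular curve over $\overline\Q$ of level dividing $2N$,
and let $I$ be the degree of $j$ on $X$. Write $h(y)=h(j(y))$, which is $0$ at
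the cusps. Sums over places $v$ carry the weights used for the absolute height.

On the $j$-line, take the uniform measure on $|j|=1$ if $v$ is infinite, and the
Dirac mass at the Gauss point if $v$ is finite. Let $\mu_v$ be its pull-back to
$X$, divided by $I$. Let $g_v(y,y')$ be the Green function of $\mu_v$ (see
\cite{Zh}). It is symmetric, has singularity $-\log|z(y)-z(y')|_v$, and has
$\mu_v$-mean zero. Summing it over a fibre of a map of modular curves gives the
Green function of the target.

Put $y\cdot y'=\sum_v g_v(y,y')$. Here $g_v(y,y)$ means
$\lim_{y'\to y}(g_v(y,y')+\log|z(y')|_v)$, for a rational uniformizer $z$ at
$y$. By Manin--Drinfeld, all the cusps and all the divisors $j^{-1}(a)/I$ have
the same class in $\mathrm{Pic}(X)\otimes\Q$. We take this class as origin.
N\'eron's decomposition of the height pairing into local symbols, applied to
$y-j^{-1}(a)/I$ and $y'-j^{-1}(a')/I$, gives Mumford's formula
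\begin{equation}\label{mum}
y\cdot y'=\frac{h(y)+h(y')}{I}-\langle y,y'\rangle .
\end{equation}
We write $\hat h(Z)=\langle Z,Z\rangle$. On a disconnected curve, different
components are orthogonal.

Put $\beta_v=C\log 2N$ if $v\mid 6N\infty$, with $C$ a large absolute constant,
and $\beta_v=0$ otherwise. Then $\beta=\sum_v\beta_v\lesssim1$.

\begin{lemm}\label{pos}
For $y\ne y'$ we have $g_v(y,y')\ge-\beta_v/I$.
\end{lemm}

\pf Summing over fibres, we may take $X=X(12N)$. By the minimum principle in
each variable, we may take $y,y'$ in the support of $\mu_v$. For
$v\nmid6N\infty$ this support is a single point, where $g_v=0$.

Let $v$ be infinite. Let $K_t$ be the hyperbolic heat kernel and $V\asymp I$ the
volume. The potential of $\mu_v$ for the hyperbolic Green function is $1/I$ times
a fixed function of $j$. So on the support
$$g_v=2\pi\int_0^\infty(K_t-1/V)\,dt+O(1/I).$$
There $K_1(y,y)$ is at most its value in level one. Selberg's bound
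$\lambda_1\ge3/16$ then gives $|K_t-1/V|\ll e^{-3t/16}$ for $t\ge1$. Use this for
$t\ge6\log I$, and use $K_t\ge0$ for smaller $t$.

Let $v\mid p$, with $p^n\,\|\,12N$ and $n\ge1$. By \cite[Ch.~13]{KM}, the regular
model over $\Z[\mu_{12N}]$ has a reduced special fibre with
$\psi=|\mathbf P^1(\Z/p^n)|$ components. They all pass through each of the
$\sigma=(p-1)I/(12\,|\SL_2(\Z/p^n)|)$ supersingular points. The measure $\mu_v$
is uniform on the components. On them, $g_v$ is $\log p/\varphi(p^n)$ times the
pseudo-inverse $L^+$ of the negative $L$ of the intersection matrix. Write
$L=\sigma\psi(1-\Pi)+L'$, where $\Pi$ has all entries $1/\psi$ and $L'$ is a
graph Laplacian. Then $L^+=(\sigma\psi+L')^{-1}-\Pi/\sigma\psi$, and the
resolvent has non-negative entries. Hence
$g_v\ge-\log p/(\varphi(p^n)\sigma\psi^2)\ge-12\log p/I$. $\Box$

\subsection{The cusps.}
The Tate curve identifies the cusps of $X_G$ with the pairs $\pm(t,\zeta)$, where
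$t:G\to\Q/\Z$ and $\zeta:\ker t\hookrightarrow\mu_\infty$ are homomorphisms. The
width is the order of $t$. So the sum $W(\cc)$ of the widths in a Galois orbit
$\cc$ is at most $T$.

Each pair $\pm t$ of order $N$ gives a single orbit $\cc_t$, which has one cusp
on each component, and $W(\cc_t)=\varphi(M)N$. There are $T^{1-o(1)}$ such $t$.

Put $r_v=1$ at finite places and $r_v=2000$ at infinite ones. The region
$|j|_v>r_v$ is a disjoint union of discs, one around each cusp. Define
$$A_t=\prod_{\mathfrak p}(\mathrm N\mathfrak p)^{-\mathrm{ord}_{\mathfrak p}
j(E)/N},$$
over the primes $\mathfrak p$ of $K$ at which $x$ lies in the disc of a cusp of
$\cc_t$. This is an integer, because $G$ has an image of order $N$ in the group
of components at $\mathfrak p$. A given rational prime divides $A_t$ for at most
$2d$ values of $t$.

\begin{lemm}\label{cusp}
We have $Q\lesssim h$. The inequalities $\ee/2\le\log A_t\le2\ee$ hold for all
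but $\lesssim d$ values of $t$. In particular $\ee\ge1/3$.
\end{lemm}

\pf Work on the component of $x$. For a cusp $c$ of width $w_c$, write
$w_cg_v(x,c)=a_{v,c}+b_{v,c}$. Here $a_{v,c}=\log(|j(x)|_v/r_v)$ if $x$ is in the
disc of $c$, and $a_{v,c}=0$ otherwise. As a function of $x$, the term $b_{v,c}$
is harmonic on that disc, so $b_{v,c}\ge-w_c\beta_v/I$ by Lemma \ref{pos}. Also
$\sum_cw_cg_v(x,c)=\log^+|j(x)|_v$, so $\sum_cb_{v,c}=O(\beta_v)$. Therefore
$\sum_c|b_{v,c}|\ll\beta_v$.

Put $a(\cc)=d\sum_v\sum_{c\in\cc}a_{v,c}$. As $x\cdot c=h/I$, we get
$$a(\cc)\le W(\cc)\,d(h+\beta)/I_G,\qquad
\sum_\cc\big|a(\cc)-W(\cc)\,dh/I_G\big|\ll d\beta .$$
Since $j(E)$ is not integral, some $a(\cc)$ is at least $\log2$. This gives
$Q\lesssim h$. Next, $a(\cc_t)=N\log A_t$, except for at most $2d$ values of $t$
affected by the infinite places. Over the others,
$\sum|\log A_t-\ee|\ll d\beta/N$. So the number of terms above $\ee/2$ is
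$\ll d\beta/N\ee\lesssim T/h\lesssim d$. For the remaining $t$ we have $A_t\ge2$.
$\Box$

\begin{lemm}\label{disc}
Suppose that $X$ covers $X(2)$ and has $n_c$ cusps. Let $y$ be a non-cuspidal
point. For each $v$ there is a disc $\mathcal D_v(y)=\{|z|_v<1\}$ in $X$, centred
at $y$, with the following properties. Call {\em inner} the points with
$|z|\le1/2$ if $v$ is infinite, and all points of the disc if $v$ is finite.
\begin{enumerate}
\item Let $y_1$ be inner. Then $g_v(y_1,y_2)=-\log|z(y_1)-z(y_2)|_v+O(\beta_v)$
for $y_2$ in the disc, and $g_v(y_1,y_2)=O(\beta_v)$ for $y_2$ outside it.
\item Either $\log^+|j|_v=O(\beta_v)$ on the disc, or $|j|_v>1$ on it.
\item $y\cdot y\le-(1/6-n_c/I)\,h(y)+O(\beta)$. If $h(y)=0$, then
$y\cdot y=O(\beta)$.
\end{enumerate}
\end{lemm}

\pf Let $\lambda$ be the Legendre function. Take $v$ infinite, and represent $y$
by $\tau$ in the standard fundamental domain. If $\mathrm{Im}\,\tau\le10$, use a
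hyperbolic disc of small fixed radius. Otherwise use the cusp disc
$\mathrm{Im}\,\tau>2$, recentred at $y$ by a M\"obius map.

Take $v$ finite. If $|j(y)|_v>1$, use the cusp disc. Otherwise use a lift of the
disc $|\lambda-\lambda(y)|_v<|16N^2|_v$. To see that it lifts, note that at each
cusp the substitution $\lambda\mapsto\lambda+16N^2u$ multiplies $q^{1/2}$ by an
element of $1+N^2u\,\Z((q^{1/2}))[[u]]$. The $N$-th root of such an element has
integral coefficients. So if a function on $X$ is integral over $\Z[j]$, then so
are its Taylor coefficients in $u$, and its Taylor series at $y$ converges for
$|u|_v<1$.

Property 2 is clear. By Lemma \ref{pos} and summation over fibres,
$$-\beta_v\le g_v(y_1,y_2)\le g_v^{X(2)}(\lambda(y_1),\lambda(y_2))+\beta_v .$$
The right side is $O(\beta_v)$ when $y_2$ approaches the boundary of the disc.
Outside the disc $g_v(y_1,\cdot)$ is subharmonic. Inside, it differs from the
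Green function of the disc by a harmonic function; in the first archimedean case
one must also subtract $\log^+|j|/I$. Property 1 follows by the maximum
principle.

With the uniformizer $\lambda-\lambda(y)$ we now have
$g_v(y,y)=\log|d\lambda/dz|_v+O(\beta_v)$. Consider
$$g_v(y,y)-\log|\lambda(1-\lambda)|_v+\log^+|\lambda|_v .$$
It is $O(\beta_v)$ if the disc is not a cusp disc. For the disc of a cusp $c$, it
is at most $-\log|q^{1/w_c}|_v+O(\beta_v)\le g_v(y,c)+O(\beta_v)$. Summing over
$v$ gives $y\cdot y+h(\lambda(y))\le\sum_c y\cdot c+O(\beta)$. Finally
$h(\lambda(y))=h(y)/6+O(1)$. If $h(y)=0$, no cusp disc occurs. $\Box$

\section{The height of a closed point.}
We prove Theorem \ref{height}.

\subsection{Notation and reminders.}
Let $L_0=\Zh^2\subset L_1$ be lattices in $\Af^2$ with $L_1/L_0=G$. Put
$$\uu=\{\alpha\in M_2(\Af):\alpha L_1\subset L_0\},\qquad
U=(1+\uu)\cap\GL_2(\Zh).$$
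Then $X_G$ is the modular curve of level $U$. Give $\GL_2(\Af)$ the Haar measure
with $\vol(U)=1$. For $g$ in this group, put $n(g)=|\det g|^{-1}$ and
$$L_g=L_0+gL_0+(g-1)L_1,\qquad n_1(g)=[L_g:gL_0],\qquad n_2(g)=[L_g:L_0].$$
Thus $n=n_1/n_2$, inversion exchanges $n_1$ and $n_2$, and $n_2(g)=1$ exactly
when $g\in1+\uu$.

The group $\GL_2(\Af)$ acts on
$\mathcal V=\varinjlim\mathrm{Pic}^0(X_{U'})(\Q)\otimes\C$ and preserves the
normalized height pairing. This space is a sum of representations attached to
newforms $f$ of weight two. Each has a fixed vector at some level
$\Gamma_1(N')$, so $A_f(\Q)$ is infinite. Kato's theorem \cite[Cor.~14.3]{Ka}
says that $A_f(\Q)$ is finite when $L(f,1)\ne0$. Hence $L(f,1)=0$ for all these
$f$.

Write $\pi$ for the action on $\mathcal V$. A real function $\Psi$ on
$\GL_2(\Af)$ is a {\em relation} if $\int\Psi(g)\pi(g)\,dg=0$. Translates of
relations are relations.

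\begin{lemm}\label{GJ}
Let $\Phi$ be a Schwartz function on $M_2(\Af)$, and let $\widehat\Phi$ be its
Fourier transform for the trace pairing. For $y>0$,
$$\int\Phi(\alpha)\frac{e^{-2\pi y\,n(\alpha)}}{n(\alpha)}\,\pi(\alpha)\,d\alpha
=\int\widehat\Phi(\alpha)\frac{e^{-2\pi n(\alpha)/y}}{n(\alpha)}\,
\pi(\alpha^{-1})\,d\alpha .$$
\end{lemm}

\pf Work on the constituent attached to $f$. Put
$Z(s)=\int\Phi(\alpha)n(\alpha)^{-1-s}\pi(\alpha)\,d\alpha$, and define $Z^*(s)$
likewise with $\widehat\Phi$ and $\pi(\alpha^{-1})$. By \cite{GJ}, $Z(s)$ is
$L(f,1+s)$ times a finite Dirichlet series, and
$$(2\pi)^{-s}\Gamma(1+s)Z(s)=-(2\pi)^{s}\Gamma(1-s)Z^*(-s).$$
The sign is the archimedean root number $i^2$. Since $L(f,1)=0$, the function
$(2\pi)^{-s}\Gamma(s)Z(s)=(2\pi)^s\Gamma(-s)Z^*(-s)$ is entire. Take its inverse
Mellin transform. $\Box$

\medskip
We shall need a volume estimate. Let $\OO\subset\Hom(L_0,L_1)$ be a lattice of
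additive volume $\upsilon$ that equals $M_2(\Z_p)$ at each $p\nmid N$. For
$Y\le T^{O(1)}$,
\begin{equation}\label{vol}
\vol\{\alpha\in\OO:\ n(\alpha)\le Y\}\lesssim T^2\upsilon\,Y^2 .
\end{equation}
Indeed, the part $n_N$ of $n(\alpha)$ supported on $N$ takes $\lesssim1$ values.
For each of them the primes of $N$ contribute $\lesssim T^2\upsilon\,n_N^2$, and
the other primes contribute $\sum_{k\le Y/n_N}\sigma_1(k)$.

\subsection{Two-sided relations.}
For $\lambda\ge2$ and $\xi>0$, put
$$\omega_\lambda(\xi)=\sum_{k\ge1}\frac{\sigma_1(k)}{k^2}
(e^{-k\xi}-e^{-k\lambda\xi})
=\sum_{i\ge1}\frac1{i^2}\log\frac{1-e^{-i\lambda\xi}}{1-e^{-i\xi}} .$$
As a function of $u=i\xi$, the logarithm decreases from $\log\lambda$ to $0$,
with derivative at least $-\lambda$. So $\omega_\lambda$ is positive, decreasing
in $\xi$, increasing in $\lambda$, and $\ll e^{-\xi}\log\lambda$. Moreover, for
$\xi'\ge\xi$,
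\begin{equation}\label{lip}
\omega_\lambda(\xi)-\omega_\lambda(\xi')\ll
\min\big(1,\lambda(\xi'-\xi)\big)^{1/2}\log\lambda .
\end{equation}

\begin{lemm}\label{two}
Let $1\le Y_1,Y_2\le T^{O(1)}$ and $\lambda=Y_1Y_2/T\ge2$. Then
$$\Psi_{Y_1,Y_2}(g)=\frac{\omega_\lambda\big(2\pi(n_1/Y_1+n_2/Y_2)\big)}{n_1n_2}$$
is a relation, and its integral is $\lesssim Y_1Y_2$.
\end{lemm}

\pf Let $\Lambda=\{(u,u')\in L_1^2:u-u'\in L_0\}$, of volume $T$. Let
$\mathcal M$ be the lattice of pairs $(\alpha_1,\alpha_2)$ with
$\alpha_1u-\alpha_2u'\in L_0$ for all $(u,u')\in\Lambda$. It has volume $T^{-2}$.
Its dual for $\mathrm{tr}(\alpha_1\alpha_1'-\alpha_2\alpha_2')$ is
$\mathcal M'=\Hom(L_0,\Lambda)$.

Apply Lemma \ref{GJ} in $\alpha_1$, and apply it backwards in $\alpha_2$. By
linearity in the Schwartz function of $(\alpha_1,\alpha_2)$, we obtain
$$\int_{\mathcal M}\frac{e^{-2\pi(n(\alpha_1)/Y_1+n(\alpha_2)/Y_2)}}
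{n(\alpha_1)n(\alpha_2)}\,\pi(\alpha_2^{-1}\alpha_1)
=\frac1{T^2}\int_{\mathcal M'}\frac{e^{-2\pi(Y_1n(\alpha_1')+Y_2n(\alpha_2'))}}
{n(\alpha_1')n(\alpha_2')}\,\pi(\alpha_2'\alpha_1'^{-1}).$$

On the left fix $g=\alpha_2^{-1}\alpha_1$. The condition is
$\alpha_2L_g\subset L_0$. There are $\sigma_1(k)$ sublattices of index $k$, and
for them $n(\alpha_i)=kn_i$.

On the right fix $g=\alpha_2'\alpha_1'^{-1}$. The condition is
$\alpha_1'L_0\subset L'_g=\{u:(u,gu)\in\Lambda\}$. The exact sequence
$0\to L_g'\to\Lambda\to L_g\to0$ shows that $L'_g$ has volume $T/n_2$. So for
index $k$ we have $n(\alpha_1')=kn_2/T$ and $n(\alpha_2')=kn_1/T$. Subtracting
the two sides gives the relation.

By the proof of (\ref{vol}), the pairs in $\mathcal M$ with
$n(\alpha_i)\le Z_i$ have volume $\lesssim T^2Z_1^2Z_2^2$. Dividing by
$\vol(\GL_2(\Zh))$, we see that $\{g:n_i\le Z_i\}$ has volume
$\lesssim Z_1^2Z_2^2$. This bounds the integral. $\Box$

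\subsection{Isogenous conjugates.}
A Hecke translate of $D$ may contain $D$, and we must control how often. Lift $x$
to a point $\tilde x$ of infinite level. Its stabilizer in $\GL_2(\Af)$ is
$\Q^\times$, since $E$ has no CM. Let $\Gamma$ be the group of $g$ such that
$\tilde xg$ is Galois conjugate to $\tilde x$. Then $\Gamma/\Q^\times$ is
compact, $|\Q^\times\backslash\Gamma U/U|\le d$, and $H=\Zh^\times\cap\Gamma U$.
Let $\bar H$ be the image of $H$ in $(\Z/N)^\times$.

Any other pair of lattices gives a group $U'$ and a datum $x'=\tilde xU'$. Call
$x'$ {\em subordinate} if $T(x')\mid T$ and $\Zh^\times\Gamma\cap U\subset U'$.
Lemma \ref{min} applies to such an $x'$, and gives
\begin{equation}\label{idx}
[\Gamma\cap U':\Gamma\cap U]\le2d/d(x')\le2\,(T/T(x'))^{4/5}.
\end{equation}

In the tree at $p$, the group $\Gamma$ fixes a vertex or inverts an edge. Call
{\em centre} the fixed vertex nearest to $L_0$, or else the end of that edge
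nearest to $L_0$. Moving $L_0$ and $L_1$ to the centre at the primes $p\nmid N$
gives a subordinate datum with the same $T$, which is again extremal. We make
this change once and for all.

For $r\in\PP$, let $\varpi_r$ be the scalar equal to $r$ at the place $r$ and to
$1$ elsewhere. Put $a_r=r\varpi_r^{-1}\in\Zh^\times$. Below, $c$ denotes positive
constants that depend only on $\eps$ and $\eta$.

\begin{lemm}\label{coinc}
\begin{enumerate}
\item $\sum_{g\in\Gamma U/U}(n_1n_2)^{-19/20}\lesssim1$.
\item If $|\bar H|\le NT^{-\eps/2}$, there is $r\in\PP$ with
$\sum_{g\in a_r^{-1}\Gamma U/U}(n_1n_2)^{-1}\le T^{-c}p_x(r)$.
\end{enumerate}
\end{lemm}

\pf {\bf First step: types.} Let $g\in\Zh^\times\Gamma$. Let $n_0$ be the
squarefree integer in the square class of $n(g)$. These $n_0$ form a group of
order at most $d$. Reduce a basis of it to echelon form. Then each $n_0$ is
divisible by the pivot primes of the basis elements it involves, and therefore
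$\sum n_0^{-\theta}\lesssim1$ for every fixed $\theta>0$.

The cyclic isogeny between $L_0$ and $gL_0$ has degree $k^2n_0$, with
$k\mid N^\infty$. Let $L^{(k)}\supset L_0$ be the lattice of index $k$ in the
direction of the centre. At each prime, $g$ fixes the class of $L^{(k)}$ or sends
it across the central edge. So $gL^{(k)}$ depends only on $k$ and $n(g)$.

Let $G_g\subset G$ be the subgroup of those $v$ with $(g-1)v\in L_0+gL_0$, and
let $s$ be its index. Then
$$n_1n_2=s^2n_0u^2\quad\text{with }k\mid u .$$
Call $(s,n_0,u,k,n(g))$ the {\em type} of $g$. Given $n_0$ and $u$, there are
$(n_0u)^{o(1)}$ choices of $k$ and $n(g)$.

Let $L'=b^{-1}L^{(k)}$, where $b\ge1$ is the least integer with
$gL'\supset L_0$. At a prime not dividing $b$, the index $[L':L_0]$ divides $k$.
At a prime dividing $b$, the index $[gL':L_0]$ divides $kn_0$. Hence
$[L'\cap gL':L_0]\le kn_0$. For $v\in G_g$ we have $gv\equiv v$ modulo $gL'$. So
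the kernel of $G_g\to\Af^2/L'$ has order at most $kn_0$.

Now let $g,g'$ have the same type, and let $G_1\subset G_g\cap G_{g'}$. Then
$g^{-1}g'$ preserves $L'$ and fixes the image of $G_1$ in $\Af^2/L'$. This lattice
and this image define a subordinate datum $x'$, with $g^{-1}g'\in U'$ and
$T/T(x')\le[G:G_1]\,kn_0$. There are two consequences.
\begin{itemize}
\item[(a)] Take $G_1=G_g=G_{g'}$ and use (\ref{idx}). For any $a\in\Zh^\times$,
the set $a\Gamma U/U$ has at most $2\sigma_1(s)(sun_0)^{4/5}$ elements of a given
type.
\item[(b)] Take $G_1=sG$. The $a$ for which a given type occurs in $a\Gamma$ lie
in one coset of $H(x')$, where $T/T(x')\le n_1n_2$. This $x'$ is determined by
$k$ and a divisor of $N$.
\end{itemize}
By (a), the sum in statement 1, taken over any $a\Gamma U/U$, is
$$\ll\sum_{s\mid T}\ \sum_{n_0}\ \sum_{u\ge1}
(sn_0u)^{o(1)}\,s^{-1/10}\,n_0^{-3/20}\,u^{-11/10}\lesssim1 .$$

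\noindent{\bf Second step: the choice of $r$.} Let $\PP_0$ attain the maximum
that defines $\kappa(x)$. Let $\pi_0\ge R^{-1/A}$ be its density and $p_0$ the
minimum of $p_x$ on it.

Suppose that a class modulo $H$ contains $P$ primes of $\PP$. Their products of
length $l=\lfloor\log N/\log2R\rfloor$ are at most $N$ and lie in one class. So
$P^l/l!\le|\bar H|\le N^{1-\eps/2}$. For small $\eta$ this gives
$p_0\le R^{-\eps/4}$.

By the first step, the types with $n_1n_2>R^{50}$ contribute
$\lesssim R^{-5/2}\le p_0/R$ for every $r$. The other types involve $\lesssim1$
data $x'$ in (b), and each satisfies $\kappa(x')\le R^{50/A}\kappa(x)$. So the
primes with $p_{x'}(r)>p_0R^{100/A}$ have density at most $\pi_0R^{-50/A^2}$.
Remove them from $\PP_0$, for all these $x'$. By (b), the remaining primes for
which a given type occurs have density at most $p_0R^{100/A}$ in $\PP$.

There are $\lesssim R^{\eps/8}$ types with $un_0\le R^{\eps/8}$. Remove also the
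primes for which one of them occurs. This costs density
$\lesssim R^{-\eps/8+100/A}=o(\pi_0)$, so at least half of $\PP_0$ is left. For
all other types $(n_1n_2)^{-1/20}\le R^{-\eps/160}$. By (a), their contribution,
averaged over the primes that are left, is $\lesssim p_0R^{101/A-\eps/160}$.
$\Box$

\subsection{Proof of the theorem.}
Let $m(g)=\langle\pi(g)D,D\rangle$, normalized so that $m(1)=\hat h:=\hat h(D)$.
This is the height pairing of $D$ with the divisor $[UgU]D/\deg[UgU]$. That
divisor is $\nu(g)D$ plus an effective divisor disjoint from $D$. For right
$U$-invariant $\Psi$ we have $\int\Psi\nu=\sum_{g\in\Gamma U/U}\Psi(g)$.

Let $\deg g$ be the degree of the cyclic isogeny attached to $g$. The isogenous
curves have height $\ll h+\log(2\deg g)$, by comparison with the Faltings height.
Put $B=Cd^2h/I_G$ with $C$ large. By (\ref{mum}) and Lemma \ref{pos},
$$b(g):=\nu(g)\,\hat h+B\log(2\deg g)-m(g)\ \ge0 .$$
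The function $b$ is invariant under $\Q^\times$, under $H$, and under inversion.

In every test function below, the region where the argument of the exponential
exceeds $R$ contributes $O(e^{-R/2})(\hat h+B)$. We ignore it. On the rest, all
logarithms are $\ll\log T$. Put $T^*=T^{1+\eps/2}R^{O(1)}$. Call $\Psi\ge0$
\begin{itemize}
\item {\em light} if $\int\Psi\nu\le T^{-c}$ and $\int\Psi\le T^*$;
\item {\em negligible} if $\int\Psi b\le T^{-c}\hat h+T^*B$.
\end{itemize}
A relation $\Psi=\Psi^+-\Psi^-$ satisfies $\int\Psi m=0$. Therefore:
\begin{equation}\label{princ}
\text{if $\Psi^+$ is light and $\Psi^-$ is negligible, then $\Psi^+$ is
negligible.}
\end{equation}

\noindent{\bf First step: a sieve.} Apply Lemma \ref{GJ} with $y=1/TR^7$ to
$$\Phi(\alpha)=\one_{1+\uu}(\alpha)\sum_{k\le R^3,\ k\mid\det\alpha}\mu(k).$$
The term of index $k$ is periodic under $k\uu$. So $\widehat\Phi$ is supported on
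$n\ge1/TR^6$, and the right side of the lemma can be ignored. On the left, $n=1$
contributes $(1-o(1))\hat h$, and $1<n\le R^3$ contributes nothing. Hence
$$\hat h\lesssim\int_{\mathcal X}\frac{|m|}{n_1},\qquad
\mathcal X=\{n_2=1,\ R^3<n_1\le TR^8\}.$$
We have $|m|\le b+\nu\hat h+B\log(2\deg)$, and $\one_{\mathcal X}/n_1$ is light by
Lemma \ref{coinc}. So it suffices to show that $\one_{\mathcal X}/n_1$ is
negligible. This will give $\hat h\lesssim T^*B$, which implies the theorem when
$\eta$ is small.

\medskip
\noindent{\bf Second step: the case $|\bar H|\le NT^{-\eps/2}$.} Fix
$Y\in[R^3,TR^8]$. Put $\lambda=\max(2,Y/T)$, $Y_2=\lambda T/Y$ and
$\Psi_0=\Psi_{Y,Y_2}$. For $r\in\PP$, let $\gamma$ run over the $r+1$ classes of
integral matrices of determinant $r$ at the place $r$, modulo $\GL_2(\Z_r)$ on
the left. Consider the relation
$$\Psi(g)=\Psi_0(g)-\frac r{r+1}\sum_\gamma\Psi_0(\gamma g).$$

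If $r\nmid n_2$, each $\gamma$ multiplies $n_1$ by $r$ and leaves $n_2$ unchanged.
So $\Psi=(\omega_\lambda(\xi)-\omega_\lambda(\xi'))/n_1n_2\ge0$, with
$\xi'-\xi=2\pi(r-1)n_1/Y$. In particular $\Psi\gg1/n_1$ when $n_2=1$ and
$Y\le n_1\le2Y$. If $r\mid n_2$, then $\Psi^+\le\Psi_0$ and $n_1n_2\ge R$. With
(\ref{lip}), we get $\Psi^+\lesssim R^{-1/20}(n_1n_2)^{-19/20}$ everywhere. So
$\Psi^+$ is light, and it remains to find one $r$ for which $\Psi^-$ is
negligible.

Let $r\mid n_2$. Write the elementary divisors of $g$ at $r$ as $r^i,r^{i'}$,
with $i\ge i'$ and $i'<0$. The $r$-part of $n_1n_2$ is $r^{|i|+|i'|}$. Put
$\phi=1/n_1n_2$.
\begin{itemize}
\item If $i\ge0$, then $\sum_\gamma\phi(\gamma g)=(r+1)\phi(\varpi_rg)$, and $r$
divides $n_1n_2(\varpi_rg)$.
\item If $i<0$, then $\sum_\gamma\phi(\gamma g)=(1+1/r)\phi(\varpi_rg)$.
\end{itemize}
In both cases $n_l(\varpi_rg)\le r\,n_l(\gamma g)$ for $l=1,2$. With
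$\Psi_1=\Psi_{2RY,\,2RY_2}$, it follows that
$$\int\Psi^-b\ll\int\big(1+r\,\one_{r\mid n_1n_2}\big)\,\Psi_1(g)\,b(a_rg)\,dg .$$
Average this over the primes in the class modulo $H$ given by Lemma
\ref{coinc}. The function $b(a_r\,\cdot)$ is the same for all of them, and only
$\lesssim1$ of them divide a given $n_1n_2$. So for one of these primes,
$$\int\Psi^-b\lesssim\frac1{p_x(r)}\int\Psi_1(g)\,b(a_rg)\,dg
\lesssim T^{-c}\hat h+T^*B .$$
The last inequality holds because $\int\Psi_1(g)m(a_rg)\,dg=0$. Now apply
(\ref{princ}) and sum over dyadic $Y$.

\medskip
\noindent{\bf Third step: the case $|\bar H|>NT^{-\eps/2}$.} The order
$\OO=\Zh+\uu$ has volume $N/T^2$, and $n\ge1/T$ on its dual $\OO'$. Differentiate
Lemma \ref{GJ} in $y$, with $\Phi=\one_\OO$. This gives the non-negative relation
$$\Omega_Y(g)=\frac1{|\bar H|}\Big(\frac1Y\,\one_\OO(g)\,e^{-2\pi n(g)/Y}
+\frac{YN}{T^2}\,\one_{\OO'}(g^{-1})\,e^{-2\pi Yn(g^{-1})}\Big).$$
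Let $\sqrt T/R^2\le Y\le TR^8$. By (\ref{vol}) and $M\le\sqrt T$, we have
$\int\Omega_Y\lesssim T^{\eps/2}(Y+TM/Y)\le T^*$.

The set $\Gamma U/U$ has at most $2d$ classes modulo $\Q_{>0}$. In each class,
the elements of $\OO$ are the positive multiples of one element, of norm $n^*$
say. They contribute at most $(Yn^*)^{-1/2}$ to the first term in the bracket. By
(\ref{vol}), the number of classes with $n^*\le Z$ is $\lesssim\min(d,NZ^2)$, so
$\sum(n^*)^{-1/2}\lesssim N^{1/4}d^{3/4}$. Likewise, each class contributes at
most $(YN/T^2)\sqrt{T/Y}$ to the second term. Since $d/N\le T^{3/10}$,
$$\int\Omega_Y\nu\lesssim T^{\eps/2}\big((d/N)^{3/4}Y^{-1/2}+d\sqrt Y\,T^{-3/2}\big)
\le T^{-1/60}.$$
Thus $R^{O(1)}\Omega_Y$ is light, and hence negligible.

If $n_2(g)=k$, then $kg\in k+\uu$ and $n(kg)=n_1n_2$. The translates of $k+\uu$
by $\bar H$ lie in $\OO$ and overlap at most $k$ times. By the invariance
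properties of $b$, the function $1/n_1n_2$ is therefore negligible on the region
\begin{equation}\label{reg}
\min(n_1,n_2)\le R^3,\qquad \sqrt T/R^2\le n_1n_2\le TR^8 .
\end{equation}
This covers the part $n_1\ge\sqrt T$ of $\mathcal X$.

For the other part, use $\Psi=\Psi_{\sqrt T,\,2\sqrt T}-\Psi_{R^2,\,2T/R^2}$. Both
terms have $\lambda=2$, so $\Psi<0$ only when $n_2>2n_1\sqrt T/R^2$. Hence
$\Psi^-$ lives on (\ref{reg}), apart from the ignored tail, and is negligible. By
(\ref{lip}), $\Psi^+\ll R^{-1/10}(n_1n_2)^{-19/20}$, so $\Psi^+$ is light.
Finally $\Psi\gg1/n_1$ when $n_2=1$ and $R^3<n_1\le\sqrt T$. Apply
(\ref{princ}). $\Box$

\section{Interpolation on the square of a modular curve.}
We prove Theorem \ref{upper}.

\subsection{Blocks.}
The group $\Aut(G)$ has order $M^2T^{1-o(1)}$ and acts on $X_G$ over $\Q$. Let
$S$ be the stabilizer of $D$. Then $|S|\le2d$, and the scalars in $S$ form
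$\bar H$. Let $S_1$ be one of the groups $\bar H$ and $S$; we choose it at the
end. Let $X'$ be a $\Q$-component of the normalized fibre product of $X_G/S_1$
and $X(2)$. Let $X$ be a geometric component of $X'$, of degree $I$ and genus
$p_X\le I$.

Take $\mathcal B\le T$ distinct translates of $D$ by automorphisms that commute
with $S_1$. They descend to $X_G/S_1$, and we call their pull-backs to $X$ the
{\em blocks}. The blocks are reduced and pairwise disjoint. They have a common
degree $d_1$, with
$$I/d_1=I_G/d=QT^{1-o(1)},\qquad d_1\lesssim d/\max(M,|S_1|).$$
Put $\delta=T^\eps/Q$. By Theorem \ref{height}, each block $D_1$ satisfies
$\hat h(D_1)\le\delta d_1h$.

The group $\Gamma_1(N)\cap\Gamma(M)$ contains a conjugate of $\Gamma_1(T)$, so
$X$ has $\lesssim T$ cusps. Formula (\ref{mum}) and Lemma \ref{disc} then give
\begin{equation}\label{block}
D_1\cdot D_1\ge-\delta d_1h,\qquad
\sum_{y\ne y'\in D_1}y\cdot y'\ge d_1h/8 .
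\end{equation}

Let $\Delta$ be the diagonal of $X\times X$. A {\em Hecke curve} is the image in
$X\times X$ of the graph of an element of $\GL_2^+(\Q)$.

\begin{lemm}\label{fix}
Let $C\ne\Delta$ be a Hecke curve whose projections have degree
$\rho\le T^{O(1)}$. Then $C\cdot\Delta\lesssim T\rho$.
\end{lemm}

\pf Pulling back to a cover does not change $(C\cdot\Delta)/\rho$. So we may take
for $X$ the curve of $\Gamma'=\Gamma_1(N)\cap\Gamma(M)\cap\Gamma(2)$, which has
index $\ll MN^2$. Near a cusp, the branches of $C$ have the form
$q'^a=\zeta q^{a'}$ in local parameters. So each of the $\lesssim T$ cusps
contributes at most $\rho$.

Let $C$ come from a primitive integral matrix of determinant $n$. Then
$n\le T^{O(1)}$, and the double coset is a union of $\rho$ cosets
$\alpha\Gamma'$. The remaining intersections are transversal, and correspond to
elliptic elements of the double coset. Their number is
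$$\ll MN^2\sum_{\alpha}\sum_\theta\mathrm{Prob}
\big(\gamma^{-1}\theta\gamma\in\alpha\Gamma'\big).$$
Here $\theta$ runs over the $\SL_2(\Z)$-classes of elliptic integral matrices of
determinant $n$, and $\gamma$ is uniform in $\SL_2(\Z/2Nn)$. Letting $\gamma$ be
uniform in $\GL_2$ instead costs a factor $\lesssim1$.

The event confines the first column $(a,c)$ of $\gamma^{-1}\theta\gamma$ to a
coset of $N\alpha\Z^2$. At each prime, one of the two basis vectors generates
$\Z_p^2/\alpha\Z_p^2$. So one of $a,c$ determines the other modulo $Nn$. The law
of $(a,c)$ is invariant under $a\mapsto a+c$ and under multiplication of $c$ by
units. Hence the probability is $\lesssim\mathbf E[\gcd(c,Nn)]/Nn$.

Let $t$ be the trace of $\theta$. Let $f$ be the part of the conductor of
$t^2-4n$ that is supported on $Nn$. There are at most $4p^{v_p(f)}$ lines modulo
$p^i$ that are stable under $\theta$. So $\mathbf E[\gcd(c,Nn)]\lesssim f$. There
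are $\lesssim1$ values of $f$, all at most $2\sqrt n$. Each confines $t$ to
$\lesssim1$ classes modulo $f$, hence to $\lesssim\sqrt n/f$ values. Each $t$
gives $\lesssim\sqrt n$ classes $\theta$. The sum over $\theta$ is therefore
$\lesssim1/N$. $\Box$

\begin{prop}\label{ample}
Let $\xi_1,\xi_2$ be the classes of the fibres of $X\times X$, and put
$\tau=I/200d_1$. Then $\tau(\xi_1+\xi_2)-\Delta$ is ample.
\end{prop}

\pf We have $Q^2\lesssim I/d_1^2$, so $p_X=o(\tau^2)$. The class thus has positive
square, and it is positive on $\Delta$ and on the fibres. Suppose that it is
non-positive on some other curve. Let $C'$ be the union of the Galois conjugates
of that curve in $X'\times X'$, and let $C=C'\cap(X\times X)$. Put
$\rho=C\cdot(\xi_1+\xi_2)$, so that $C\cdot\Delta\ge\tau\rho$.

Adjunction on each component gives $C^2\ge-2p_X\rho$. The Hodge index theorem then
gives
$$(\tau-1)^2\rho^2\le(C\cdot\Delta-\rho)^2\le2p_X(\rho^2/2+2p_X\rho).$$
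Hence $\rho\ll d_1^2$.

Take a prime $\ell\ll\log T$ that does not divide $2N$. The Galois
representations of distinct newforms are irreducible and not isomorphic
\cite{Ri}. So the Hecke operator $\mathsf T_\ell$ commutes with every
endomorphism of $\mathrm{Pic}^0(X')$ defined over $\Q$, and in particular with
the one induced by $C'$. Therefore
$(\mathsf T_\ell C'-C'\mathsf T_\ell)(y-y')$ is principal whenever $y,y'$ lie on
one component. Its positive part has degree $\ll\ell\rho=o(I)$, whereas the
gonality is at least $7I/800$ \cite{Ab}. So this divisor is zero. As no fibre
occurs in $C'$, we conclude that $\mathsf T_\ell C'=C'\mathsf T_\ell$ as
correspondences.

Let $\Sigma$ be the finite set of non-cuspidal points at which some branch of $C'$
is ramified or reaches a cusp. Away from the cusps $\mathsf T_\ell$ is \'etale. So
the analogous set is $\Sigma$ for $\mathsf T_\ell C'$, and is the inverse image of
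$\Sigma$ under $\mathsf T_\ell$ for $C'\mathsf T_\ell$. Hecke orbits are infinite,
so $\Sigma$ is empty. The same holds for the transpose of $C'$. Each component of
$C$ therefore lifts to an automorphism of the upper half-plane that commensurates
$\SL_2(\Z)$, and so is a Hecke curve. Since $QT\lesssim\tau$, this contradicts
Lemma \ref{fix}. The Nakai--Moishezon criterion concludes. $\Box$

\begin{prop}\label{det}
$\displaystyle\ee\lesssim\frac1Q+\frac M{\mathcal B}\,(1+d_1^2\delta^2)$.
\end{prop}

\pf Let $\delta'$ be a rational number between $\max(\delta,1/d_1)$ and twice
that. With $X$ fixed, let $m\to\infty$ through sufficiently divisible integers.
Put
$$w=m/100d_1,\qquad k=w/\delta'\le m/100 .$$
Let $\mathcal H$ be the space of functions on $X$ whose polar divisor is bounded
by that of $j^w$. For $F\in\mathcal H\otimes\mathcal H$, put
$$\|F\|_v=\sup\ |F(y,y')|_v\,\max(1,|j(y)|_v)^{-w}\max(1,|j(y')|_v)^{-w}.$$
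The space $\mathcal H$ has a basis of functions $j^if$, with $f$ in a finite set
that does not depend on $w$. So $\mathcal H\otimes\mathcal H$ has a basis of
$O(m^2)$ elements whose norms are bounded independently of $m$, and are at most
$1$ outside a fixed finite set of places.

\medskip
\noindent{\bf First step: a flag.} We cut $\mathcal H\otimes\mathcal H$ down to
zero by a sequence of linear forms. Each form is non-zero on the common kernel of
the earlier ones.
\begin{enumerate}
\item For $r=0,\dots,m-1$ in turn, impose vanishing to order $r+1$ along
$\Delta$. Use the $r$-th Taylor coefficient of $F(y,\cdot)$ at $y$, for points
$y$ at which $j$ is a root of unity. This needs $\ll mI$ forms for each $r$.
\item For $0\le s,t<k$ in lexicographic order, take the Taylor coefficient of
bidegree $(s,t)$ at each pair $(y,y')$ of distinct points of one block.
\item Finish with values at pairs of points at which $j$ is a root of unity.
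\end{enumerate}
We must check that all the forms in 2 are independent on the kernel of 1. By
Proposition \ref{ample}, there is a function with half the allowed poles that
vanishes to order $m$ along $\Delta$ and vanishes at none of the pairs. The other
half of the poles interpolates arbitrary $k$-jets at all points of all blocks, in
each variable, because $\mathcal Bd_1k=o(wI)$. The products of these functions
give the independence.

Define the {\em height} of a form as the sum over $v$ of the logarithm of its norm
on the kernel of the earlier forms. Apply the product formula to the determinant
of all the forms on our basis. It shows that the sum of the heights is at least
$-O(m^2\log m)$.

The forms in 3 have height at most $0$. By Lemma \ref{disc} and Cauchy's
inequality, those in 1 have height $\ll m\beta$.

\medskip
\noindent{\bf Second step: a Schwarz lemma.} Consider the form of bidegree $(s,t)$
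at a pair $(y,y')$ in a block $D_1$. Fix $v$, and take $F$ in the preceding kernel
with $\|F\|_v\le1$.

If $y'$ is an inner point of $\mathcal D_v(y)$, use this disc for both variables
and divide $F$ by $(z-z')^{m-2k}$. Otherwise $g_v(y,y')=O(\beta_v)$; then use
$\mathcal D_v(y)\times\mathcal D_v(y')$ and do not divide. On a disc where
$|j|_v>1$, multiply also by $j^{-w}$. The resulting function $F_1$ is analytic and
bounded by $e^{O(m\beta_v)}$; at an infinite place we restrict to
$|z|,|z'|\le7/8$.

The function $F_1$ still vanishes to order $2k$ along $\Delta$. So at every point
of $D_1\times D_1$ in the bidisc, its Taylor coefficients of bidegree
$\le(s,t)$ vanish, except perhaps the one of bidegree $(s,t)$.

In the first variable, take as nodes the points of $D_1$ in the disc, each $s$
times, and $y$ once more. At an infinite place keep only those with $|z|\le3/4$.
Do the same in the second variable with $t$ and $y'$. The divided difference of
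$F_1$ on these nodes equals its coefficient of bidegree $(s,t)$ at $(y,y')$,
divided by
$$\prod_{y_1\ne y}(z(y)-z(y_1))^s\prod_{y_2\ne y'}(z'(y')-z'(y_2))^t .$$
It is at most $e^{O(\beta_v(m+kd_1))}$, by Cauchy's formula at an infinite place
and by the ultrametric inequality at a finite one. Express these products by Lemma
\ref{disc} and sum over $v$. The height of the form is at most
$$2wh-(m-2k)\,y\cdot y'-s\,y\cdot D_1-t\,y'\cdot D_1+O\big(\beta(m+kd_1)\big).$$

\noindent{\bf Third step: summation.} Sum over the pairs in $D_1$. By
(\ref{block}), the main terms add up to at most
$$\frac{md_1h}{50}-\frac{49}{50}\cdot\frac{md_1h}8+\frac{md_1h}{50}
\le-\frac{md_1h}{20}.$$
Summing over $(s,t)$ and over the blocks, we get
$$\mathcal Bk^2\,md_1h\ll\beta\,\mathcal Bk^2d_1^2(m+kd_1)+\beta\,m^3I+o(m^3).$$
Hence $h\lesssim d_1/\delta'+Id_1\delta'^2/\mathcal B$. Since
$\ee=\varphi(M)d_1h/I$ and $Md_1\lesssim d$, the proposition follows. $\Box$

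\subsection{Proof of the theorem.}
Put $P=\max(M,|\bar H|)$. As $Q^5\ge T^{1+5\eps}$, we have
$d^2\delta^2\le QT^{1-3\eps}$.

Take first $S_1=\bar H$, and use translates by all of $\Aut(G)$. Then
$d_1\lesssim d/P$, and we can take $\mathcal B$ with
$M/\mathcal B\lesssim(M+|S|/M)/T\ll1/N+1/Q$. Proposition \ref{det} gives
$$\ee\lesssim\frac1Q+\frac1N+T^{-3\eps}\,\frac QM\Big(1+\frac{|S|}{P^2}\Big).$$
This proves the theorem if $|S|\le P^2$ or if $Q|S|\le T^{2\eps}MP^2$.

If both conditions fail, take $S_1=S$ and use the diamond translates. Then
$d_1\lesssim d/|S|$ and $\mathcal B=\varphi(N)/|\bar H|$. So
$$\frac M{\mathcal B}\lesssim\frac{MP^2}T\le2T^{-2\eps},\qquad
\frac M{\mathcal B}\,d_1^2\delta^2\lesssim T^{-3\eps}\,\frac{QMP^2}{|S|^2}
\le T^{-3\eps}\,\frac QM .$$
Proposition \ref{det} concludes again. $\Box$

\section{Congruence lemma.}
We prove Proposition \ref{lower}. If $M\ge Q/R^2$, it follows from Lemma
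\ref{cusp}. So we assume $M<Q/R^2$, that is, $d<N/R^2$. We must show that
$\ee\gg Q/R^5$.

\subsection{Notation and reminders.}
Discard the $2$-part of $G$ if $8\nmid N$, and the $3$-part if $9\nmid N$. This
changes $T$, $N$ and $\ee$ by bounded factors. We keep the field $K$ and replace
$D$ by its image cycle; Lemma \ref{cusp} still holds. As $\varphi(M)\le d$, we
have $M<N$.

For $p\mid N$, let $Z_p$ be the kernel of $(\Z/N)^\times\to(\Z/(N/p))^\times$. It
is cyclic, of order $2$ if $p=2$ and of order at least $3$ otherwise. Put
$Z_2=\{1\}$ if $N$ is odd. A function on $G$, or on $\Hom(G,\Q/\Z)$, is
{\em primitive} if it is odd and its averages under each $Z_p$, $p\mid N$,
vanish. Such a function is supported on the elements of order $N$.

Each $v\ne0$ in $G$ gives an Eisenstein series $s_v$ of weight one on $X_G$,
defined over $\Z[1/2N]$. At the cusp $(t,\zeta)$ its value is $\frac12-\{t(v)\}$
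if $t(v)\ne0$, and $\frac12(1+\zeta(v))/(1-\zeta(v))$ otherwise.

The series $s_v$ lies in a sum of representations $1\boxplus\chi$. So the
Petersson product of $s_vs_{v'}$ with a vector in the representation of a newform
$f$ is a Rankin--Selberg integral. It is a multiple of $L(\bar f,1)$ \cite{Ja}.
Hence the cuspidal part of $s_vs_{v'}$ involves only newforms with $L(f,1)\ne0$.
On $X_1(N)$ this is due to Borisov and Gunnells \cite{BG}. By Kato's theorem, this
cuspidal part comes from a quotient of the Jacobian that has finitely many
rational points.

Let $\phi$ be a primitive function on $G$, and put $s_\phi=\sum\phi(v)s_v$. Its
value at the cusp $(t,\zeta)$ is $(\Theta\phi)(t)$ plus a function of
$(\ker t,\zeta)$, where
$$(\Theta\phi)(t)=\sum_{t(v)\ne0}\phi(v)\Big(\frac12-\{t(v)\}\Big).$$
The first term is supported where $t$ has order $N$, and the second where $\ker t$
has order $N$. These two sets are disjoint, because $M<N$.

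On the eigenspace of a primitive odd character $\chi$ modulo $N$, the map $\Theta$
is the Fourier transform multiplied by $L(\chi,0)$ and divided by a Gauss sum. So
$\Theta$ is a bijection between the two spaces of primitive functions. The map
$2N\Theta$ is integral and has norm at most $NT$. Its determinant between the two
lattices of integral primitive functions is therefore a non-zero integer of size
at most $T^{2T}$.

Fix $\ell\in\PP$. Let $\log_\ell$ be the $\ell$-adic logarithm, with
$\log_\ell\ell=0$. Put
$$D^+=\mathsf T_\ell D,\qquad D^-=D+\ell\langle\ell\rangle D .$$
The reduction of $D$ modulo $\ell$ is stable under Frobenius. By the
Eichler--Shimura congruence, $D^+$ and $D^-$ have the same reduction. So
differentials can be integrated from $D^-$ to $D^+$ inside residue discs. We view
forms of weight two as differentials.

\begin{lemm}\label{integral}
For primitive $\phi,\phi'$ with values in $\Z_\ell$,
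$$\int_{D^-}^{D^+}s_\phi s_{\phi'}=(\ell-1)N\sum_{\pm t}
(\Theta\phi)(t)\,(\Theta\phi')(t)\,\log_\ell(A_t/A_{t/\ell}).$$
\end{lemm}

\pf The cuspidal part has integral zero, because $D^+-D^-$ is torsion in the
quotient from which it comes.

Let $Z$ be a cuspidal divisor of degree zero on each component. Let $u_Z$ be the
modular unit, with rational exponents, that has divisor $Z$ and norm $1$ from each
component to the $j$-line. Extend $Z\mapsto u_Z$ linearly. The Eisenstein part of
$s_\phi s_{\phi'}$ is $d\log u_Z$, where $Z$ is the divisor of residues. Our
normalization commutes with $\mathsf T_\ell$ and $\langle\ell\rangle$. So the
integral is $\log_\ell u_{Z'}(D)$, where $Z'$ is the pull-back of $Z$ by
$\mathsf T_\ell-1-\ell\langle\ell\rangle$.

Let $o(t,\zeta)$ be the order of $u_Z$ in $q$; it is the value of
$s_\phi s_{\phi'}$ at the cusp. By the Tate curve, the order of $u_{Z'}$ is
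$$\ell\,o(t,\zeta^\ell)+o(\ell t,\zeta)-o(t,\zeta)-\ell\,o(\ell t,\zeta^\ell).$$
This operation kills the functions of $(\ker t,\zeta)$. It leaves
$$Z'=-(\ell-1)N\sum_{\pm t}(\Theta\phi)(t)\,(\Theta\phi')(t)\,
(\cc_{t/\ell}-\cc_t).$$

It remains to evaluate on $D$ the unit $u$ with divisor $\cc_t-\cc_{t/\ell}$. At
each finite place, $-\log|u|_v=g_v(\cdot,\cc_t-\cc_{t/\ell})$. On a geometric
component of $X_G$, the two cusps involved have the same multiplicative subgroup.
So they reduce to the same component of each fibre \cite[Ch.~13]{KM}, and their
discs have the same boundary point. Thus $|u|_v=1$ outside the two discs, and
$|u|_v=|q|_v^{\pm1/N}$ inside them. Hence $u(D)=A_t/A_{t/\ell}$ in
$\Q^\times\otimes\Q$. $\Box$

\medskip
Put $k=8\lfloor Q/R^3\rfloor$ and $A_t^*=\prod_{a\in Z_2}A_{at}$.

\begin{lemm}\label{cong}
For all but $\lesssim T/R^2$ values of $t$, we have
$\log_\ell(A^*_t/A^*_{t/\ell})\equiv0\pmod{\ell^{k/4}}$.
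\end{lemm}

\pf Suppose that $s_\phi$ vanishes on $kD^-$, and at the cusps that lie in the
residue discs of $D^-$. These are $\ll k\ell d$ linear conditions on $\phi$. In
one of these discs, $D^\pm$ are defined by distinguished polynomials $P^\pm$ over
an unramified extension of $\Z_\ell$, and $P^+=P^-+\ell P_1$. The differential is
$(P^-)^k\psi\,dz$, with $\psi$ an integral power series. Up to sign, its integral
is the residue along the boundary of the disc of
$$(P^-)^k\,\psi\,\log(1+\ell P_1/P^-)\,dz .$$
The first $k$ terms of the logarithm give no residue. The other terms are
divisible by $\ell^{k/2}$. So the integral in Lemma \ref{integral} is divisible by
$\ell^{k/2}$, for every $\phi'$.

Let $\mathcal F$ be the lattice of primitive $\Z_\ell$-valued functions of $t$. At
most $O(T\log T/k)$ elementary divisors of $\Theta$ exceed $\ell^{k/8}$. So there
are saturated sublattices $\mathcal F_1,\mathcal F_2\subset\mathcal F$, of corank
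$\ll k\ell d+T\log T/k\ll T/R^2$, such that the bilinear form
$$(F,F')\mapsto\sum_{\pm t}F(t)F'(t)\log_\ell(A_t/A_{t/\ell})$$
vanishes modulo $\ell^{k/4}$ on $\mathcal F_1\times\mathcal F_2$. Modulo
$\ell^{k/4}$ it is therefore a sum of $\ll T/R^2$ forms of rank one.

Choose generators $z_p$ of the groups $Z_p$. Put
$$F_t=(1-[-1])\prod_{p\mid N}(1-[z_p])\,\one_{\{t\}},$$
and define $F'_t$ in the same way with $z_p^{-1}$. Both are primitive, and their
supports have $\lesssim1$ points. By our conditions on $N$, and since $N>5$, the
product $F_tF'_t$ is the indicator function of $\pm Z_2t$. So the value of the
form at $(F_t,F'_t)$ is $\log_\ell(A^*_t/A^*_{t/\ell})$.

Consider the $t$ for which this value is non-zero modulo $\ell^{k/4}$. Choose
greedily a proportion $T^{-o(1)}$ of them so that different $t$ have disjoint
supports. They give a diagonal submatrix whose diagonal entries are non-zero
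modulo $\ell^{k/4}$. Its size must be $\ll T/R^2$. $\Box$

\subsection{Proof of the proposition.}
Suppose that $\ee\le Q/R^5$. By Lemma \ref{cusp}, for all but $\lesssim d$ values
of $t$ the integer $A_t^*$ is prime to $\ell$ and satisfies
$2\le A_t^*\le\exp(4\ee)$. For these $t$ we have $(A^*_t)^{\ell-1}<\ell^{k/4}$.
So the congruence of Lemma \ref{cong} becomes an equality: for each
$\ell\in\PP$,
$$A^*_t=A^*_{t/\ell}\ge2\quad\text{for all but a proportion $o(1)$ of the }t .$$

Put $l=\lfloor\log N/\log2R\rfloor$, which is bounded. Choose $t$ and
$\ell_1,\dots,\ell_l\in\PP$ at random. With probability $1-o(1)$, we have
$A^*_t=A^*_{t/\ell_1\cdots\ell_l}\ge2$. So there is one $t$ for which this holds
for half of the tuples. The products $\ell_1\cdots\ell_l$ are at most $N$, and
they take at least $N^{1-o(1)}/R$ values.

A prime factor of $A^*_t$ then divides $A_{t'}$ for at least $N^{1-o(1)}/R$
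values of $t'$. But it divides at most $2d\ll N/R^2$ of them. This contradiction
proves Proposition \ref{lower}, and with it Corollary \ref{main}. $\Box$

\bigskip
\noindent{\bf Acknowledgements.} The use of the winding quotient comes from Merel
\cite{Me}, and in non-prime level from Parent \cite{Pa}. The operator
$\mathsf T_\ell-1-\ell\langle\ell\rangle$ appears in \cite{Pa2}, where it kills
rational torsion. The positivity argument of Section 3 starts from Mumford's
\cite{Mu}, and the centre of the tree is used as in Elkies \cite{El}. Section 4
follows Laurent's method of interpolation determinants, in the form given by Bost
\cite{Bt}. Recognizing a Hecke curve by its behaviour under Hecke operators is an
idea of Edixhoven \cite{Ed}. The products of Eisenstein series in Section 5 are
those of Borisov and Gunnells \cite{BG}, and the congruences there are analogous
to those of Wieferich and Furtw\"angler for Fermat's equation.

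\end{document}
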